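\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\hpg}[3]{{}_2\mathrm{F}_{\!1}\!\left(\left.{#1\atop #2}\right|#3\right)}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\hf}{\tfrac12}

\title{Closed forms and algebraic values\\ of Gauss hypergeometric functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dihedral Gauss hypergeometric functions have closed forms at every argument, while the so-called strange evaluations hold at special arguments only. We find all closed forms at arguments $z\ne0,1$ with irreducible monodromy and a free parameter entering linearly with rational slopes. They are the dihedral ones, Kummer's, and eleven further families. We then prove that these families account for all algebraic values at algebraic points, once the denominator of the rational parameters exceeds an absolute constant. Consequently, one finite set contains the exceptional sets of all Gauss functions with rational parameters and irreducible, infinite, non-arithmetic monodromy.
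\end{abstract}

\section{Introduction}

Some values of the Gauss function $F(a,b;c;z)=\hpg{a,\,b}{c}{z}$ can be written with elementary and gamma functions. Here are typical examples:
\begin{align}
\hpg{t,\,t+\frac12}{2t+1}{z}&=\left(\frac{1+\sqrt{1-z}}2\right)^{-2t},\label{dihedral}\\
\hpg{a,\,b}{1+a-b}{-1}&=\frac{\Gamma(1+a-b)\,\Gamma(1+\frac a2)}{\Gamma(1+a)\,\Gamma(1+\frac a2-b)},\label{kummer}\\
\hpg{2t,\,2t+\frac13}{t+\frac56}{-\frac18}&=\left(\frac{16}{27}\right)^t
\frac{\Gamma(t+\frac56)\,\Gamma(\frac23)}{\Gamma(t+\frac23)\,\Gamma(\frac56)},\label{strange1}\\
\hpg{3t,\,t+\frac16}{\frac12}{9+i0}&=\frac{1+e^{2\pi i(t+1/6)}-e^{4\pi i(t+1/6)}}{2\cdot64^t},\label{strange2}\\
\hpg{\frac1{12},\,\frac5{12}}{\frac12}{\frac{1323}{1331}}&=\frac34\sqrt[4]{11}.\label{isolated}
\end{align}
The first function is dihedral, and Vidunas \cite{Vi} evaluated all functions contiguous to it. The second formula is Kummer's. The next two, quoted from \cite{BF}, are \emph{strange evaluations}: one parameter is free and the argument is fixed. The last formula \cite{BW} has no free parameter.

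Strange evaluations were studied by Gosper, Gessel and Stanton \cite{GS}, and computers have produced many more \cite{AZ}. Ebisu \cite{Eb} tabulated those coming from contiguous relations with shifts of size at most $6$. Iwasaki \cite{Iw} posed the problem of finding all of them. He obtained arithmetic necessary conditions in certain real regions; see \cite{IK} for recent progress. Beukers and Forsg{\aa}rd \cite{BF} expressed one such condition in terms of Belyi maps. These conditions leave infinitely many shifts to be examined.

Formula (\ref{isolated}) belongs to a question of Siegel. For rational $a,b,c$, the \emph{exceptional set} consists of the algebraic $z$ at which $F$ is algebraic. Wolfart \cite{Wo} related it to complex multiplication. By his work and that of Cohen--W\"ustholz \cite{CW} and Edixhoven--Yafaev \cite{EY}, the set is finite when the monodromy group is irreducible, infinite and not arithmetic. That theorem treats one triple $(a,b,c)$ at a time. Formula (\ref{strange2}) shows that algebraic values keep appearing as the triple varies.

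This paper answers the first problem for rational slopes, and proves a finiteness theorem for the second that is uniform in the parameters.

Section \ref{sec:list} gives the complete list of closed forms with a free parameter (Theorem \ref{th:list}). Besides (\ref{dihedral}) and (\ref{kummer}) there are eleven families, up to the standard symmetries. We claim no novelty for individual entries, for which see \cite{GS,Eb,Iw}. The new statement is that there are no others.

Section \ref{sec:values} shows that the same list governs values without a free parameter. If the common denominator of $a,b,c$ exceeds an absolute constant, every algebraic value at an algebraic point lies in a listed family. Hence \emph{the union of the exceptional sets, over all triples with irreducible, infinite, non-arithmetic monodromy, is finite} (Corollary \ref{cor:values}). This follows from a statement of Andr\'e--Oort type about abelian varieties of unbounded dimension (Theorem \ref{th:split}), which is proved in Section \ref{sec:proof}.

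We assume irreducible monodromy throughout; otherwise $F$ reduces to incomplete beta integrals. Our proof does not give a numerical value for the absolute constant.

\section{Preliminary facts}

For Euler integrals, their cohomology and their monodromy we refer to \cite{DM,BH,BF}.

\subsection{The hypergeometric equation}

To $F(a,b;c;z)$ with $z\neq0,1$ we attach four points and four \emph{exponents} with sum $2$:
\[
(p_1,p_2,p_3,p_4)=(0,1,1/z,\infty),\qquad \mu=(b,\;c-b,\;1-a,\;1+a-c).
\]
Congruences between exponents are taken modulo $\ZZ$. The form
\[
\omega_\mu=x^{\mu_1-1}(1-x)^{\mu_2-1}(1-zx)^{\mu_3-1}\,dx
\]
defines a rank one local system $L_\mu$ on $X=\PP^1\setminus\{p_1,\dots,p_4\}$, with monodromy $e^{2\pi i\mu_j}$ at $p_j$. For the Pochhammer loop $\gamma_1$ around $0$ and $1$ we have
\begin{equation}\label{euler}
\int_{\gamma_1}\omega_\mu=(1-e^{2\pi i\mu_1})(1-e^{2\pi i\mu_2})\,B(\mu_1,\mu_2)\,F(a,b;c;z).
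\end{equation}
Other branches of $F$ are obtained by deforming the loop.

We call $\mu$ \emph{non-resonant} if no $\mu_j$ is an integer. This is equivalent to irreducibility of the monodromy of the hypergeometric equation. In that case $\omega_\mu,\partial_z\omega_\mu$ is a basis of the twisted de Rham cohomology of $X$, and integration identifies the twisted homology with the space of solutions.

\emph{Equivalence} of pairs $(\mu,z)$ is generated by integer shifts of $\mu$, by $(\mu_j)\mapsto(1-\mu_j)$, and by simultaneous permutations of the $\mu_j$ and the $p_j$. A permutation replaces $z$ by the new cross-ratio. Thus equivalence combines contiguity, the symmetry $a\leftrightarrow b$, and Kummer's 24 solutions.

A pair is \emph{dihedral} if $\mu\equiv(t,t,\hf-t,\hf-t)$ in some order. It is of \emph{Kummer type} if two exponents are congruent and some M\"obius map interchanges the two corresponding points and fixes the other two. These are the pairs equivalent to those in (\ref{dihedral}) and (\ref{kummer}).

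\subsection{Closed forms}

A \emph{closed form} is a finite sum of meromorphic functions $g(t)$, each satisfying $g(t+r)/g(t)\in\CC(t)$ for some positive integer $r$. Closed forms make up a ring. It contains the exponentials, the functions $\Gamma(qt+\beta)^{\pm1}$ with $q\in\QQ^*$, and the meromorphic functions with a rational period. It is preserved by the substitutions $t\mapsto qt+\beta$.

A \emph{family} consists of a fixed $z\ne0,1$ and a line of exponents
\[
\mu(t)=\alpha+tk,\qquad \alpha\in\CC^4,\quad k\in\QQ^4\setminus\{0\},
\]
such that no $\mu_j(t)$ is an integer constant. We identify families that differ by a substitution $t\mapsto qt+\beta$. The family is \emph{summable} if $F(a,b;c;z)/\Gamma(c)$ is a closed form in $t$.

\subsection{The main observation}

Rescale $t$ so that $k$ is a primitive integer vector, and put
\[
\varphi(x)=x^{k_1}(1-x)^{k_2}(1-zx)^{k_3},\qquad d=\deg\varphi,\qquad L=L_\alpha .
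\]
Let $s$ be the number of non-zero $k_j$. Above $\CC^*$ there lie $s-2$ critical points of $\varphi$, counted with multiplicity, and $4-s$ of the points $p_j$. Their images form a set $\Sigma$ with one or two elements. The local system $V=\varphi_*L$ on $\CC^*\setminus\Sigma$ has rank $d$ and is singular at each point of $\Sigma$.

In a basis indexed by the sheets of $\varphi$, the monodromy group $G$ of $V$ consists of monomial matrices. Hence $V$ is semisimple. Let $P$ be the induced permutation group of the sheets. We call the local monodromies at $\Sigma$ and their conjugates \emph{inner} elements, and denote by $G_0$ the group they generate. It is transitive on the sheets, because $\varphi$ is not a proper power.

The space $V^0$ of $G_0$-invariants is the sum of the constituents of $V$ of the form $u^\beta$, where $u$ is the coordinate on $\CC^*$. By transitivity and adjunction,
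\begin{equation}\label{V0}
\dim V^0\le1,\qquad V^0\ne0\iff\alpha\in\CC k+\ZZ^4 .
\end{equation}
Write $V=V^0\oplus V'$ and $V^-=(-\varphi)_*L$.

\begin{theorem}\label{th:obs}
A family is summable if and only if $V'$ is reducible or $V\cong V^-$. In particular, summability does not depend on the branch of $F$ and is preserved by equivalence.
\end{theorem}
\begin{proof}
We use the algebraic Mellin transform of Loeser and Sabbah \cite{LS}. Let $\nabla$ be the connection of $L_{\alpha+tk}$. The cokernel of $\nabla:\OO(X)[t]\to\Omega^1(X)[t]$ carries the operator $u:\eta(t)\mapsto\varphi\,\eta(t+1)$. With $t=-u\,\partial_u$ it becomes a $D$-module on $\CC^*$, the direct image of the connection of $L$.

The map $\varphi$ is finite over $\CC^*$, and $L$ has non-trivial monodromy at every $p_j$ above $\CC^*$. So this $D$-module is the middle extension of $V$, and it is semisimple. Tensoring with $\CC(t)$ kills exactly the summands $u^\beta$, and turns the other simple summands into simple difference modules. Thus we get a semisimple difference module $\cM$ of rank two, whose length is that of $V'$.

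Let $\cM_r$ be $\cM$ with the operator $u^r$. The same argument for $\varphi^r$ shows that $\cM_r$ is semisimple, of the same length as the direct image of $V'$ under $u\mapsto u^r$. By Mackey's criterion, some $\cM_r$ is reducible exactly when $V'$ is reducible or is isomorphic to its translate by a root of unity other than $1$. That root of unity must preserve $\Sigma$, so it is $-1$. Therefore the stated condition means that some $\cM_r$ is reducible, and then $\cM_2$ is reducible.

Integration over $\gamma_1$ maps $\cM$ to meromorphic functions of $t$, and takes $u$ to the shift $t\mapsto t+1$. The map is not zero, since $F$ and $\partial_zF$ do not vanish together. If $\cM_2$ is reducible, then (\ref{euler}) is a closed form with at most two terms. If all $\cM_r$ are simple, the map is injective and (\ref{euler}) generates a copy of $\cM_r$ for each $r$. It cannot then lie in a sum of modules of rank one.
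\end{proof}

\section{The list of closed forms}\label{sec:list}

\begin{theorem}\label{th:list}
A family is summable if and only if it is dihedral, of Kummer type, or equivalent to an entry of the following table.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{r|l|l|l}
&(a,b;c)&z&\text{exponents, up to equivalence}\\ \hline
1&(3t,\,3t+\hf;\,2t+\frac56)&-\frac13,\ \frac19&(t,\,3t,\,\hf-t,\,\hf-3t)\\
2&(4t,\,4t+\frac13;\,2t+\frac56)&-\frac18,\ \frac{-5\pm3\sqrt3}4&(t,\,2t,\,\frac13-t,\,\frac23-2t)\\
3&(6t,\,2t+\frac13;\,4t+\frac23)&\frac{1\pm\sqrt{-3}}2&(t,\,t,\,t,\,-3t)\\
4&(6t,\,4t+\frac16;\,2t+\frac56)&-7\pm4\sqrt3,\ 17\pm12\sqrt2&(t,\,3t,\,\hf-2t,\,\hf-2t)\\
5&(\hf,\,t;\,2t)&-2\pm2\sqrt2&(t,\,t,\,\hf-2t,\,\hf)\\
6&(\hf,\,t;\,3t)&\frac34&(t,\,2t,\,\hf-3t,\,\hf)\\
7&(\hf-t,\,2t;\,3t)&-1&(t,\,t+\hf,\,2t,\,\hf-4t)\\
8&(t+\frac14,\,3t;\,4t)&-8&(t,\,3t,\,\frac14-t,\,\frac34-3t)\\
9&(-2t,\,t;\,3t)&\frac{3\pm\sqrt5}2&(t,\,2t,\,2t,\,-5t)\\
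10&(3t+\hf,\,t;\,\hf-2t)&9\pm4\sqrt5&(t,\,5t,\,\hf-3t,\,\hf-3t)\\
11&(t-\hf,\,5t;\,6t)&-4&(t,\,5t,\,\hf-t,\,\hf-5t)
\end{array}
\]
In the last column the exponents are given modulo $\ZZ$, after a change of the parameter $t$.
\end{theorem}

Sections \ref{sc:red} and \ref{sc:sym} derive the exponents from the two alternatives in Theorem \ref{th:obs}. Section \ref{sc:arg} determines the remaining arguments and proves the converse.

\subsection{Monomial matrices}

Call an ordered pair of sheets \emph{admissible} if every element of $G$ that fixes both sheets multiplies the two basis vectors by the same number. The commutant of $G$ has a basis indexed by the $P$-orbits of admissible pairs, each basis matrix being supported exactly on its orbit.

Suppose that all diagonal matrices in $G$ are scalar. Let $m$ be the least common multiple of the positive $k_j$. The $m$th power of a loop around $0$ is diagonal, so
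\begin{equation}\label{rule}
m\alpha_i/k_i\equiv m\alpha_j/k_j\qquad\text{whenever }k_i,k_j>0 .
\end{equation}
The same holds for the negative $k_j$.

\begin{lemma}\label{lm:mono}
Suppose that $V'$ is reducible.
\begin{enumerate}
\item Some pair of distinct sheets is admissible. If $P$ is primitive, all diagonal matrices in $G$ are scalar.
\item If $P$ is doubly transitive, all pairs are admissible and $V^0=0$.
\item If, in addition, every inner element fixes a basis vector, then $V$ has no invariant line. Moreover, $P$ is then not triply transitive, and is neither $\mathrm{PSL}_3(2)$ of degree $7$ nor $\mathrm{AGL}_1(5)$ of degree $5$.
\end{enumerate}
\end{lemma}
\begin{proof}
The commutant has dimension at least $2+\dim V^0$. This gives the first two parts, because an orbit of pairs of distinct points under a primitive group forms a connected graph.

In part 3, a vector spanning an invariant line has no zero coordinate. It is therefore fixed by the inner elements, contrary to $V^0=0$.

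Let $A$ commute with $G$, with zero diagonal and all other entries non-zero. The function $\chi(x,y,w)=A_{xy}A_{yw}/A_{xw}$ of three distinct sheets is $P$-invariant. If it is constant, we scale $A$ to get $\chi=1$. Then $I+A$ has rank one, and its image is an invariant line. This excludes triple transitivity. It also excludes $\mathrm{PSL}_3(2)$. Indeed, $\chi$ is constant on the triangles of the Fano plane, and the identity
\[
\chi(x,y,w)\,\chi(x,w,v)=\chi(x,y,v)\,\chi(y,w,v),
\]
with $x,y,w$ on a line and $v$ off it, gives the same value on collinear triples.

Finally, $V$ is a projective representation of $P$ by part 1. The group $\mathrm{AGL}_1(5)$ has trivial Schur multiplier and irreducible degrees $1$ and $4$, so it would also give an invariant line.
\end{proof}

\subsection{The reducible case}\label{sc:red}

Assume that $V'$ is reducible. Then $d\ge2$, so $s\ge3$. Recall that a transitive group generated by transpositions is $S_d$, and one generated by $3$-cycles is $A_d$. We write $k$ up to order and sign, and shift $t$ so that $\alpha_1=0$.

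\emph{Case 1: $s=3$.} Here $P=S_d$, so all pairs are admissible. Let $p$ be the point $p_j$ with $k_j=0$, let $\epsilon\ne1$ be the monodromy of $L$ at $p$, and let $q$ be the critical point above $\CC^*$.

If $\varphi(p)\ne\varphi(q)$, there is a diagonal non-scalar inner element, which is impossible. If $p=q$, the square of an inner element is $\mathrm{diag}(\epsilon,\epsilon,1,\dots,1)$. Hence $d=2$ and $k=(1,1,-2,0)$, and the family is of Kummer type by (\ref{rule}).

Otherwise an inner element is the direct sum of a transposition and $\mathrm{diag}(\epsilon,1,\dots,1)$. Admissibility forces $\epsilon=-1$ and $d=3$. So $\varphi=x(1-x)^2$, $q=\frac13$ and $p=\frac43$. By (\ref{rule}) we get row 6.

\emph{Case 2: $s=4$ and $|\Sigma|=2$.} The inner elements are transpositions, and Lemma \ref{lm:mono} forces $d=2$. By (\ref{rule}), $\mu\equiv(t,t,\delta-t,\delta-t)$ with $2\delta\equiv0$. Since $V^0=0$, the family is dihedral.

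\emph{Case 3: $s=4$ and the inner elements are $3$-cycles.} Lemma \ref{lm:mono} leaves $d=3$, or $d=4$ with $P=A_4$. By (\ref{rule}) and (\ref{V0}), the vectors $k=(1,1,1,-3)$, $(1,2,-1,-2)$ and $(1,3,-2,-2)$ give the exponents of rows 3, 2 and 4. There remains
\begin{equation}\label{1313}
\mu\equiv(t,\,3t,\,\delta-t,\,3\delta-3t),\qquad 4\delta\equiv0,\quad\delta\not\equiv0 .
\end{equation}
Here $V$ is the sum of two invariant planes. The cubes of the local monodromies at $0$, $\Sigma$, $\infty$ are $1$, $1$, $e^{6\pi i\delta}$. Determinants on one plane give $6\delta\equiv0$. So $\delta\equiv\hf$, as in row 1.

\emph{Case 4: the inner elements are double transpositions, and $P$ is primitive.} If $d=4$, then $G_0$ induces the Klein four-group. As $G/G_0$ is cyclic, $P=A_4$, and the loops around $0,\infty$ are $3$-cycles. We get (\ref{1313}), that is, the exponents of row 1 or row 8.

Let $d\ge5$. By Jordan's theorem on groups of minimal degree four, a primitive group with a double transposition contains $A_d$ or has degree at most $8$ \cite[\S3.3]{DiM}. Those not containing $A_d$ are
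\[
D_5,\ \mathrm{AGL}_1(5);\qquad \mathrm{PSL}_2(5),\ \mathrm{PGL}_2(5);\qquad \mathrm{PSL}_3(2);\qquad \mathrm{AGL}_3(2),
\]
of degrees $5,6,7,8$ respectively. Lemma \ref{lm:mono} leaves only $D_5$ and $\mathrm{PSL}_2(5)$. The loops around $0$ and $\infty$ have four cycles in total. So $D_5$ gives $k=(1,2,2,-5)$ and the exponents of row 9. The group $\mathrm{PSL}_2(5)$ gives the exponents of row 10, or $(t,5t,\delta-t,5\delta-5t)$ with $\delta\not\equiv0$.

In the last case take $A$ as in the proof of Lemma \ref{lm:mono}, scaled so that all $A_{xy}A_{yx}=1$. Every triple of sheets is reversed by some element of $P$, so $A_{xy}A_{yw}A_{wx}=\pm1$. After rescaling the basis, all non-zero entries of $A$ are $\pm1$. The non-zero entries of any element of $G$ then agree up to sign. So $\varphi_*L^{\otimes2}$ has a $G_0$-invariant vector, and (\ref{V0}) gives $2\delta\equiv0$. These are the exponents of row 11.

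\emph{Case 5: the inner elements are double transpositions, and $P$ is imprimitive.} Write $\varphi=\varphi_1\circ\varphi_2$ with both degrees at least $2$. Since $k$ is primitive, $\varphi_1$ has a critical point above $\CC^*$. All its preimages under $\varphi_2$ are critical for $\varphi$, which has just two simple critical points above $\CC^*$. Hence $\deg\varphi_2=2$, and $\varphi_1$ has a single simple critical point above $\CC^*$. So $\varphi_1$ has three zeros and poles, and two of them are the branch values of $\varphi_2$. We may take $\varphi_2=x^2$, with the points $p_j$ at $0,\infty,\pm1$.

The sheets form $m=d/2$ blocks $\{x,\bar x\}$. If the pairs $(x,\bar x)$ are admissible, then $L$ is invariant under $x\mapsto-x$ and the family is of Kummer type. Assume that they are not.

The inner elements act as the reflections $(x\,y)(\bar x\,\bar y)$ of the root system of type $\mathsf D_m$. They generate a transitive group, so all these reflections occur. For $m\ge3$ it follows that $P$ is transitive on pairs of sheets from different blocks. This also holds for $m=2$, where $k=(1,1,2,-4)$ and $|P|=8$. So all those pairs are admissible, and the diagonal matrices in $G$ are scalar. For $m=2$, (\ref{rule}) now gives row 7.

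Let $m\ge3$. For distinct blocks $B,B'$, a product $g_{BB'}$ of two inner elements interchanges the sheets within $B$ and within $B'$, and fixes all other basis vectors. It is the only element of $G$ with this property. An inner element interchanging $B'$ and $B''$ acts trivially on $B$ and conjugates $g_{BB'}$ to $g_{BB''}$. So the restriction $g_B$ of $g_{BB'}$ to the plane of $B$ does not depend on $B'$. By uniqueness, $\bigoplus_Bg_B$ commutes with $G$. Then $(x,\bar x)$ is admissible, a contradiction.

\subsection{The symmetric case}\label{sc:sym}

Assume now that there is an isomorphism $\iota:V\to V^-$. Then $\Sigma=\{v,-v\}$.

Suppose that $\iota$ can be chosen monomial. It then comes from a M\"obius map $\sigma$ with $\varphi\circ\sigma=-\varphi$ and $\sigma^*L\cong L$. This map permutes the $p_j$ and preserves their exponents modulo $\ZZ$. Its two fixed points are zeros or poles of $\varphi$. So the family is of Kummer type. From now on we suppose that no monomial isomorphism exists; in particular $d\ge2$.

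If $\iota$ has no zero entry, a loop that fixes a sheet of $\varphi$ and a sheet of $-\varphi$ acts on both by the same number. The powers of loops around $0$ and $\infty$ then give
\begin{equation}\label{rule2}
\alpha_j\equiv(k_j/k_i)\,\alpha_i\qquad\text{whenever $k_j/k_i$ is a positive integer.}
\end{equation}

Let $s=3$. The loops around one point of $\Sigma$ act on $V$ by transpositions and on $V^-$ by diagonal matrices. So they commute, whence $d=2$. Comparing eigenvalues and eigenvectors, we see that $\epsilon=-1$ in the notation of Case 1, and that $\iota$ has no zero entry. Now (\ref{rule2}) gives the exponents of row 5. With $\varphi=x(1-x)$, the condition $\Sigma=-\Sigma$ reads $\varphi(1/z)=-\frac14$, so $z=-2\pm2\sqrt2$.

Let $s=4$. If $d=2$, the two double covers are isomorphic, so $V^-\cong\varphi_*L'$. Then $L'$ is $L$ or its image under the deck transformation, and a monomial isomorphism exists. So $d\ge3$.

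The inner elements are reflections that transpose two sheets. After rescaling the basis along a spanning tree of transpositions, $G_0$ contains the permutation matrices. It then consists of the monomial matrices whose non-zero entries lie in some group $C\subset\CC^*$ and have product $1$. If $C=1$, then $V$ and $V^-$ are twists of permutation representations of $S_d$ by the same character. An automorphism of $S_d$ preserving transpositions is inner, so again a monomial isomorphism exists. Thus $m=|C|\ge2$ and $V^0=0$.

The preimages under $\iota$ of the coordinate lines form a $G_0$-orbit of $d$ lines. A line with $j$ non-zero coordinates, $2\le j<d$, has an orbit of size at least $\binom djm^{j-1}>d$. So $\iota$ has no zero entry. The orbit of a line without zero coordinates is infinite if $m=\infty$, and has size at least $m^{d-1}/\gcd(m,d)$ otherwise. Hence $(d,m)=(3,3)$ or $(4,2)$. These are two of the known reflection groups with several systems of imprimitivity; compare \cite{Co} and \cite[\S5]{BH}.

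By (\ref{rule2}) and (\ref{V0}) we get the exponents of row 2, those of row 4, or (\ref{1313}). In the last case $C=\{\pm1\}$, so (\ref{V0}) for $L^{\otimes2}$ gives $\delta\equiv\hf$, as in row 1.

\subsection{The arguments}\label{sc:arg}

Dihedral families and families of Kummer type are summable by (\ref{dihedral}) and (\ref{kummer}). Row 5 reduces to (\ref{kummer}) by the quadratic transformation
\[
F(\hf,t;2t;z)=(1-z)^{-1/4}\,F\!\left(\tfrac14,\,t-\tfrac14;\,t+\hf;\,\tfrac{z^2}{4z-4}\right).
\]

\emph{Rows 6--10.} The exponents of rows 8, 9, 10 arose only in Case 4. There $\varphi$ corresponds to a subgroup of index $4,5,6$ in the spherical triangle group $A_4,D_5,A_5$. That subgroup is unique up to conjugacy. So $\varphi$, and with it $z$, can be read off from the identities
\begin{align*}
1+8x-64x^3(1-x)&=(1+4x-8x^2)^2,\\
x(x^2-5x+5)^2-4&=(x-4)(x^2-3x+1)^2,\\
(x^2+10x+5)^3-1728x&=(x^2+22x+125)(x^2+4x-1)^2 .
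\end{align*}

Conversely, in rows 6--9 the three local monodromies have orders $(2,2,3)$, $(2,2,4)$, $(2,3,3)$, $(2,2,5)$ modulo scalars. So $G$ has order at most $6,8,12,10$ modulo scalars. Since $(\dim V')^2=9,16,16,16$, the system $V'$ is reducible. In row 10 the group is $A_5$ modulo scalars, and the stabilizer of two sheets is generated by scalars and an inner element. So all pairs are admissible and $V=V'$ is reducible.

\emph{Rows 1--4.} Let $F_0(j)=F(t,t+\frac13;2t+\frac56;j)$. Here $k=(1,1,-1,-1)$ and no two exponents are congruent. By the two preceding subsections, no branch of $F_0(j)$ is a closed form for $j\ne0,1,\infty$. Goursat's transformations \cite{Vi2} express the functions in rows 1--4 as $R(z)^{-3t}F_0(j(z))$, where $R^3$ is the denominator of
\[
j=\frac{27z(1-z)^2}{(1+3z)^3},\quad \frac{64z(1-z)^3}{(1+8z)^3},\quad
\frac{\frac{27}4z^2(1-z)^2}{(1-z+z^2)^3},\quad \frac{108z(1-z)^4}{(1+14z+z^2)^3}.
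\]
So summability requires $j(z)\in\{1,\infty\}$. At those points Gauss's connection formulas do give a closed form. The solutions $z\ne0,1$ are the tabulated values, together with $-1,\hf,2$ in row 3 and $-1$ in row 4. The latter give families of Kummer type.

\emph{Row 11.} We have
\[
F(t-\hf,\,5t;\,6t;\,4x(1-x))=F(2t-1,\,10t;\,6t;\,x).
\]
The right side is equivalent to the function in row 9 at the argument $1-1/x$. That function is summable exactly at $-1$ and $(3\pm\sqrt5)/2$. These give $4x(1-x)=1$, which is excluded, and $4x(1-x)=-4$. The proof of Theorem \ref{th:list} is complete. \qed

\section{Algebraic values}\label{sec:values}

From now on $\mu$ is rational and non-resonant, and $z\neq0,1$ is algebraic. Call $(\mu,z)$ \emph{listed} if it is dihedral, of Kummer type, or equivalent to a member of a family in the table. Listed pairs that are not dihedral have $z$ in a fixed finite set.

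The set of listed pairs is stable under Galois conjugation of $z$. It is also stable under multiplication of $\mu$ modulo $\ZZ$ by an integer $r$ prime to $6$ and to the denominator, because $r\alpha\equiv\pm\alpha$ in the last column of the table.

\subsection{The abelian varieties}

The following construction is standard \cite{DM,Wo}. Let $N\ge3$ be a common denominator of the $\mu_j$. Put $\zeta=e^{2\pi i/N}$ and $E=\QQ(\zeta)$, and let $\sigma_r$ be the embedding $\zeta\mapsto\zeta^r$. The smooth projective curve
\[
Y:\quad y^N=x^{N\mu_1}(1-x)^{N\mu_2}(1-zx)^{N\mu_3},
\]
which may be disconnected, has the automorphism $g:y\mapsto\zeta y$. Let $J=J_N(\mu,z)$ be the image of $\Psi=\prod_{p\mid N}(1-g^{N/p})$ in its Jacobian, where $p$ runs over primes. Then $\OO_E$ acts on $J$, and $H=H_1(J,\QQ)$ has dimension two over $E$.

We say that $J$ \emph{splits} if it is the sum of two proper $E$-stable abelian subvarieties $J_1,J_2$. These have complex multiplication by $E$, with types $\Phi_1,\Phi_2$. Replacing $N$ by a multiple extends the scalars of $H$, so it preserves splitting.

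Let $\Delta=\{\nu\in(0,1)^4:\sum\nu_j=2\}$, and write $\{r\mu\}$ for the vector of fractional parts. The $\sigma_r$-eigenspace of holomorphic forms on $J$ is a line exactly when $\{r\mu\}\in\Delta$. It is then spanned by $\omega_{\{r\mu\}}$. Such an $r$ exists if and only if the monodromy of the hypergeometric equation is infinite \cite{BH}. By Schwarz's list, finite monodromy with a large denominator is dihedral.

If the monodromy is infinite, the semisimple algebra $\cA=\mathrm{End}_E(J)\otimes\QQ$ is commutative, because it preserves both Hodge lines in such an eigenspace. So $\cA=E\times E$ if $J$ splits, and $\cA$ is a field otherwise.

\begin{theorem}\label{th:split}
There is an absolute constant $N_0$ with the following property. If $\mu$ has least common denominator $N>N_0$ and $J_N(\mu,z)$ splits, then $(\mu,z)$ is listed.
\end{theorem}

No bound on the degree or the height of $z$ is assumed. The theorem does not cover complex multiplication by a quadratic field extension of $E$, which is not needed for algebraic values.

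\subsection{Consequences for transcendence}

The next lemma is essentially Wolfart's argument \cite{Wo}. We include it in order to cover all integer shifts of the parameters and all branches.

\begin{lemma}\label{lm:wust}
Suppose that the monodromy is infinite and $c\notin\ZZ_{\le0}$. If some branch of $F(a,b;c;z)$ is algebraic, then $J$ splits.
\end{lemma}
\begin{proof}
We use W\"ustholz's theorem in the following form \cite[Chapter 9]{HW}. Let $A$ be a semi-abelian variety over $\overline\QQ$, and suppose that an algebraic de Rham class $\eta$ has period zero on $\gamma\in H_1(A,\QQ)$. Then $\gamma$ comes from a connected algebraic subgroup on which $\eta$ vanishes.

The form $\omega_\mu$ is of the second kind on $Y$. Both it and a lift of $\gamma_1$ give non-zero classes on $J$. Up to an algebraic factor, $B(\mu_1,\mu_2)$ is a period of a group $A_0$. Here $A_0=\mathbb G_m$ if $c\in\ZZ$, and otherwise $A_0$ is the Jacobian of the Fermat curve of degree $N$. So (\ref{euler}) is a vanishing period on $J\times A_0$.

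If $J$ and $A_0$ have no common simple factor, the subgroup is a product. Then $\omega_\mu$ vanishes on a non-zero abelian subvariety of $J$. Being an eigenform, it vanishes on the $E$-stable subvariety that this generates. So $J$ splits.

Suppose that there is a common simple factor and that $\cA$ is a field. Then $J$ is isogenous to a power of this factor, which has complex multiplication by a field $E_0$ isomorphic to a subfield of $E$ \cite{KR}. As $E_0\subset\cA$ and $E/\QQ$ is Galois, we get $E_0\subset E$. Then $\cA=\mathrm{End}_E(H)$, which is not commutative.
\end{proof}

We call the monodromy \emph{arithmetic} if some Galois conjugate of the projective monodromy group is an arithmetic Fuchsian group.

\begin{corollary}\label{cor:values}
Let $a,b,c\in\QQ$ with $a,b,c-a,c-b\notin\ZZ$ and $c\notin\ZZ_{\le0}$. Suppose that $z\ne0,1$ and some branch of $F(a,b;c;z)$ are both algebraic.
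\begin{enumerate}
\item If the least common denominator of $a,b,c$ exceeds an absolute constant, then $(\mu,z)$ is listed.
\item If the monodromy is infinite and not arithmetic, then either $(\mu,z)$ is listed or $(a,b,c\bmod\ZZ;\,z)$ lies in a fixed finite set. In particular, $z$ lies in a finite set that does not depend on $a,b,c$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part 1 follows from Theorem \ref{th:split}, Lemma \ref{lm:wust} and Schwarz's list. It leaves finitely many $\mu$ modulo $\ZZ$ in part 2. For each of them, the split varieties $J_N(\mu,z)$ lie in finitely many isogeny classes. By Edixhoven and Yafaev \cite{EY}, a curve in a moduli space of abelian varieties with infinitely many isogenous CM points is a Shimura curve. The monodromy would then be arithmetic. So only finitely many $z$ occur.
\end{proof}

\subsection{Two lemmas on splitting}

\begin{lemma}\label{lm:M}
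There is an absolute constant $M$, divisible by $12$, with the following property. If $(\mu,z)$ is listed and not dihedral, and $N$ is $M$ times the least common denominator of $\mu$, then $J_N(\mu,z)$ splits.
\end{lemma}
\begin{proof}
For a row of the table write $\mu\equiv\alpha+tk$ as in the last column. Then $(\varphi^2)_*L_\mu=(\varphi^2)_*L_\alpha\otimes u^{t/2}$. The first factor is one of finitely many local systems with finite monodromy, so its constituents are defined over a fixed cyclotomic field. By the proof of Theorem \ref{th:obs}, two of them are singular somewhere on $\CC^*$.

For Kummer type, put the two fixed points at $0,\infty$ and take $\varphi=x$. Then $(\varphi^2)_*L_\mu$ is the sum of two singular characters, of order dividing twice the denominator.

In both cases, for suitable $M$, each of the two constituents contributes an $E$-line to $H^1(X,L_\mu)$. These lines are cut out by idempotents in the group algebra of a finite Galois cover. So they are Hodge substructures.
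\end{proof}

For $\beta\in E$ let $\|\beta\|$ be the largest absolute value of its conjugates. We use the same notation for vectors over $E$.

\begin{lemma}\label{lm:galois}
Suppose that the monodromy is infinite and $J$ splits. Put $n=[E(z):E]$. Then $\mathrm{End}(J)$ contains $(\beta,0)$ and $(0,\beta)$ for some non-zero $\beta\in\OO_E$ with $\|\beta\|\le(nN)^C$. The constant $C$ is absolute.
\end{lemma}
\begin{proof}
The $\beta\in\OO_E$ with $(\beta,0)\in\mathrm{End}(J)$ form a non-zero ideal; let $I$ be its norm. Consider the first $n+1$ primes $p\equiv1\pmod N$ that do not divide $I$. By Linnik's theorem in the form \cite[Corollary 18.8]{IwK}, they are at most $Z=(N(n+\log I))^C$. For each of them choose an id\`ele $s_p$ of $E$ that is a uniformizer at one prime above $p$ and is $1$ elsewhere. Put
\[
\mathcal N_p=\Big(\prod_{\sigma\in\Phi_1}\sigma^{-1}s_p,\ \prod_{\sigma\in\Phi_2}\sigma^{-1}s_p\Big),\qquad H_\ZZ=H_1(J,\ZZ).
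\]
By the main theorem of complex multiplication \cite[\S11]{Mi}, the lattice $\mathcal N_pH_\ZZ$, with the Riemann form divided by $p$, defines a conjugate of $J$ under $\mathrm{Aut}(\CC/E)$. With polarization and $\OO_E$-action, there are at most $n$ such conjugates up to isomorphism. So for two primes $p\ne p'$ there is $\theta\in E\times E$ with
\[
\theta\,\mathcal N_{p'}H_\ZZ=\mathcal N_pH_\ZZ,\qquad \theta\bar\theta=p/p'.
\]

At $p$ and $p'$ the lattice is a module over $\OO_E\times\OO_E$. Hence $p'\theta=(\pi_1,\pi_2)$ preserves $H_\ZZ$. Since the monodromy is infinite, $\Phi_1\ne\Phi_2$. So $\pi_1$ and $\pi_2$ have different valuations at some prime above $p$.

Thus $\beta=\pi_1-\pi_2$ is a non-zero element of our ideal, with $\|\beta\|\le2Z$. It follows that $I\le(2Z)^N$. This implies $\log I\le(nN)^C$, and then $Z\le(nN)^C$, with larger constants $C$.
\end{proof}

\section{Large denominators}\label{sec:proof}

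We now prove Theorem \ref{th:split}. First we bound the degree of $z$, following the strategy of Pila and Zannier \cite{PZ} with constants independent of $N$. Then we construct an auxiliary function \emph{of the parameters}. It shows that a quotient of two solutions is almost periodic along a line, and Theorem \ref{th:list} identifies that line.

Both steps use the fact that a non-zero algebraic integer has norm at least $1$. For $\beta\in\OO_E$, $B\geq1$ and $0<\kappa\le1$ this says:
\begin{equation}\label{norm}
\text{if }\|\beta\|\le B\text{ and }|\sigma_r\beta|<B^{-1/\kappa}\text{ for at least $\kappa\,\phi(N)$ values of $r$, then }\beta=0.
\end{equation}

\subsection{A sequence of counterexamples}

Suppose that there is a sequence of unlisted pairs $(\mu,z)$ with split $J$ and with denominators tending to infinity. We suppress the index, pass to subsequences freely, and take the denominators large. From now on $N$ is $M$ times the least common denominator, and $n=[E(z):E]$.

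All conjugates of $z$ over $E$ give split varieties with the same types $\Phi_1,\Phi_2$. After permuting the four points, we may assume that at least $n/3$ of these conjugates, including $z$, lie in
\[
\Omega=\{z:\ 0<|z|\le1,\ |z|\le|1-z|\},\qquad |\arg z|\le\pi .
\]
The monodromy is infinite. After replacing $\mu$ by some $\{r\mu\}$, we may therefore assume that $\mu\in\Delta$.

Choose a torsion coset in $(\RR/\ZZ)^4$ of least dimension $m$ that contains infinitely many $\mu$. Then $1\le m\le3$. We may assume that all $\mu$ lie in one affine subspace $\cB\subset\RR^4$ above this coset.

Let $q_0$ be the order of the coset. By minimality, a character that is not constant on the coset takes at $\mu$ roots of unity whose orders tend to infinity. Their normalized traces down to $\QQ(e^{2\pi i/q_0})$ tend to zero. By Weyl's criterion, the points $r\mu$ with $r\in(\ZZ/N\ZZ)^*$, $r\equiv1\pmod{q_0}$, become equidistributed in the coset.

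We distinguish the \emph{logarithmic case}, where $c=1$ on all of $\cB$, from the \emph{ordinary case}. Fix a closed ball $U\subset\cB\cap\Delta$ of radius less than $1/100$. In the ordinary case we take it disjoint from the hyperplane $c=1$. Then
\[
S=\{r\in(\ZZ/N\ZZ)^*:\ \{r\mu\}\in U\}
\]
has at least $2\kappa\,\phi(N)$ elements, for a fixed $\kappa>0$. For $r\in S$ the embedding $\sigma_r$ lies in exactly one of $\Phi_1,\Phi_2$. We number the types so that $S_1=\{r\in S:\sigma_r\in\Phi_1\}$ has at least $\kappa\,\phi(N)$ elements.

Below, $C$ and the implied constants may depend on $\cB,U,\kappa$, but not on the member of the sequence.

\subsection{Periods and heights}

For $z\in\Omega$ we keep $\gamma_1$ in a fixed small neighbourhood of $[0,1]$. In the ordinary case let $\gamma_2$ be its image under the automorphism $x\mapsto1/(zx)$ of $X$. In the logarithmic case let $\gamma_2$ be the Pochhammer loop around $0,\infty$ built from the circles $|x|=\hf$ and $|x|=2/|z|$ and the ray $\arg x=\pi-\hf\arg z$. Put
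\[
f(\nu,z)=(f_1,f_2)=\Big(\int_{\gamma_1}\omega_\nu,\ \int_{\gamma_2}\omega_\nu\Big),\qquad
W(\nu,z)=\begin{pmatrix}f\\ z\,\partial_zf\end{pmatrix}.
\]
These functions are entire in $\nu$.

Let $a,b,c$ now denote the parameters of $\nu$. For $\nu\in\cB$ near $U$, the classical local expansions give the following facts. The function $f_1$ is holomorphic and non-zero at $z=0$. In the ordinary case, so is $z^{c-1}f_2$. In the logarithmic case,
\begin{equation}\label{logexp}
f_2/f_1=w_1(\nu)\big(\log z+\psi(a)+\psi(b)-2\psi(1)+O(z)\big).
\end{equation}
Here $\psi=\Gamma'/\Gamma$, the error term is holomorphic, and $w_1$ is non-zero and invariant under integer shifts. In both cases
\begin{equation}\label{wronsk}
\det W=w_2(\nu)\,z^{1-c}(1-z)^{c-a-b-1},\qquad w_2(\nu)\ne0 .
\end{equation}

\begin{lemma}\label{lm:height}
Let $z\in\Omega$ be any algebraic number for which $J_N(\mu,z)$ splits, and let $n=[E(z):E]$. There are non-zero $\xi_z,\xi'_z\in\OO_E^2$ with $\|\xi_z\|,\|\xi'_z\|\le(nN)^C$ and the following property. For $r\in S$, the vector $f(\{r\mu\},z)$ is proportional to $\sigma_r\xi_z$ if $\sigma_r\in\Phi_1$, and to $\sigma_r\xi_z'$ if $\sigma_r\in\Phi_2$.

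Moreover, $\log(1/|z|)$ is at most $C\log(nN)$ in the ordinary case and at most $(nN)^C$ in the logarithmic case.
\end{lemma}
\begin{proof}
Put $\ell=1+\log(1/|z|)$. For a cycle $\gamma$ on $Y$, let $|\gamma|$ be the supremum of $|\int_\gamma\eta|$ over holomorphic forms of $L^2$-norm one. This is the Hodge norm, so intersection numbers satisfy $|\gamma\cdot\gamma'|\ll|\gamma||\gamma'|$. The form
\[
\langle\gamma,\gamma'\rangle=\sum_{j\bmod N}(\gamma\cdot g^j\gamma')\,\zeta^j
\]
is non-degenerate on $H$ and on each $H_1(J_i,\QQ)$, and it is $E$-linear in $\gamma$. On integral cycles its values lie in $\OO_E$, with $\|\langle\gamma,\gamma'\rangle\|\ll N|\gamma||\gamma'|$. The endomorphism $\epsilon=(\beta,0)$ of Lemma \ref{lm:galois} has operator norm $\|\beta\|$, and $\Psi$ has operator norm at most $N$.

First consider the logarithmic case, with $z$ small. The annulus $2<|x|<1/(2|z|)$ lifts isomorphically to $Y$. Apply $\Psi$ to a lift of its core circle, and call the resulting class $\delta$. The Cauchy--Schwarz inequality on the annulus gives $|\delta|\ll N\ell^{-1/2}$. We have $\langle\delta,\delta\rangle=0$, since distinct lifts are disjoint. Also $\delta\ne0$, since the period of $\omega_\mu$ is a non-zero multiple of $F(a,b;1;z)$.

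If $\langle\epsilon\delta,\delta\rangle=0$, then $\epsilon\delta\in E\delta$. So $E\delta$ would be one of the $H_1(J_i,\QQ)$, and these are not isotropic. Hence $1\le\|\langle\epsilon\delta,\delta\rangle\|\le(nN)^C/\ell$, which bounds $\ell$.

The loops $\gamma_1,\gamma_2$ are commutators, so they lift to closed loops on $Y$. They are covered by $O(\ell)$ discs whose doubles lie in $X$. By the mean value inequality the lifts have norm $O(\ell)$. In the ordinary case both have norm $O(1)$, by conformal invariance. Applying $\Psi$, we get integral classes $\hat\gamma_1,\hat\gamma_2$ of norm at most $(nN)^C$. By (\ref{wronsk}) they form an $E$-basis of $H$.

For $j=1$ or $2$, the linear form $\lambda(\gamma)=\langle\epsilon\gamma,\hat\gamma_j\rangle$ is non-zero, and its kernel is $H_1(J_2,\QQ)$. If $r\in S$ and $\sigma_r\in\Phi_1$, integration of $\omega_{\{r\mu\}}$ is a $\sigma_r$-linear form with the same kernel. So we can take $\xi_z=(\lambda(\hat\gamma_1),\lambda(\hat\gamma_2))$. The vector $\xi_z'$ is obtained in the same way from $(0,\beta)$.

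Finally, consider the ordinary case with $z$ small. Both coordinates of $f$ are non-zero on $U$. One of them, the same throughout $U$, is $O(|z|^{1/C})$ times the other. Apply (\ref{norm}) to that coordinate of whichever of $\xi_z,\xi_z'$ serves at least half of $S$. This gives $\ell\le C\log(nN)$.
\end{proof}

\subsection{The degree of the argument}

\begin{lemma}\label{lm:degree}
Along our sequence, $n\ll N$.
\end{lemma}
\begin{proof}
Put $\rho_1=1$. For units $\rho_2,\rho_3$ modulo $N$, let $S_2$ be the set of $r$ such that $r\rho_1,r\rho_2,r\rho_3\in S_1$. Its average size is at least $\kappa^3\phi(N)$. Only $O(\phi(N))$ choices of $(\rho_2,\rho_3)$ make the local exponent differences of two of the $\rho_i\mu$ agree modulo $\ZZ$ and signs. So we can avoid these choices and have $|S_2|\ge\hf\kappa^3\phi(N)$.

For $r\in S_2$ put $\nu^{(i)}=\{r\rho_i\mu\}$. The three projective monodromy representations are pairwise non-conjugate. Each is irreducible and infinite with rational exponents, hence Zariski dense in $\mathrm{PGL}_2$. By Goursat's lemma the joint monodromy is dense in $\mathrm{PGL}_2^3$. Therefore
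\begin{equation}\label{dense}
z\longmapsto\big(f(\nu^{(1)},z),\,f(\nu^{(2)},z),\,f(\nu^{(3)},z)\big)\quad\text{has Zariski dense image in }(\PP^1)^3 .
\end{equation}

Cover $\Omega$ by finitely many images of a real square. Near $0$ use $z=\exp(-1/s+i\vartheta)$, and divide $f$ by its dominant term $1$, $z^{1-c}$ or $\log z$. The normalized vector is bounded away from zero. It is $C^\infty$ on the closed square, and each derivative is bounded uniformly for $\nu\in U$.

Let $h$ be a large integer, $l=(h+1)^3$, and let $B=(nN)^C$ bound all $\|\xi_z\|$. Take $l$ conjugates $z$ in a subsquare of side $\delta$. Evaluate the $l$ monomials of multidegree $(h,h,h)$ at the points
\begin{equation}\label{points}
(\xi_z,\ \sigma_{\rho_2}\xi_z,\ \sigma_{\rho_3}\xi_z),
\end{equation}
and let $\beta\in\OO_E$ be the determinant. Then $\|\beta\|\le l!\,B^{3hl}$.

For $r\in S_2$, the rows of $\sigma_r\beta$ are, up to factors $O_h(B^{3h})$, the values of $l$ smooth functions of two real variables. Taylor expansion, as in the determinant method of Bombieri and Pila \cite{BP}, gives
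\[
|\sigma_r\beta|\ll_h B^{3hl}\,\delta^{\,l^{3/2}/C},
\]
because $l$ distinct monomials in two variables have total degree $\gg l^{3/2}$. By (\ref{norm}), $\beta=0$ if $\delta$ is a small multiple, depending on $h$, of $B^{-C/\sqrt h}$. Here $C$ does not depend on $h$. So all points (\ref{points}) from one subsquare lie on a hypersurface of multidegree $(h,h,h)$.

Apply one $\sigma_r$ with $r\in S_2$. By (\ref{dense}), the hypersurface cuts out a discrete set of $z$. As the hypersurface and the $\nu^{(i)}\in U$ vary, these sets form a family definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$ \cite{vdDM}. Hence they have $O_h(1)$ elements. Summing over the $O(\delta^{-2})$ subsquares gives $n\ll_h(nN)^{C/\sqrt h}$. It remains to fix $h$ with $C/\sqrt h\le\hf$.
\end{proof}

We return to our single $z\in\Omega$ and write $\xi=\xi_z$. The two lemmas give $\|\xi\|\le N^C$. Together with direct estimates on the contours, they also give
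\begin{equation}\label{growth}
|f(\nu,z)|\le N^{C(1+|\nu|)}\ \text{ on }\cB_\CC,\qquad
|f|\gg1\ \text{ and }\ |\det W|\ge N^{-C}\ \text{ near }U,
\end{equation}
where $\cB_\CC$ is the complexification of $\cB$. For the first bound in the logarithmic case, note that $|\omega_\nu|\le e^{C(1+|\nu|)}|dx/x|$ on $\gamma_2$ when $c=1$.

\subsection{An auxiliary function}

Fix an integer $K>1+2/\kappa$, and put $h=2(K+3)^4$ and $D=\lceil\log^2N\rceil$. Write $\mathbf e(\nu)=(e^{2\pi i\nu_1},e^{2\pi i\nu_2},e^{2\pi i\nu_3})$.

\begin{lemma}\label{lm:aux}
There are polynomials $P_0,\dots,P_h\in\ZZ[X_1,X_2,X_3]$, of degree less than $D$ in each variable and with coefficients bounded by $e^D$, such that the function
\[
\Theta(\nu)=\sum_{i=0}^hP_i(\mathbf e(\nu))\,f_1(\nu,z)^i\,f_2(\nu,z)^{h-i}
\]
has the following property. For at least $\hf\kappa\,\phi(N)$ values $r\in S_1$,
\begin{equation}\label{good}
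\Theta(\{r\mu\})=0\qquad\text{and}\qquad\max_i|P_i(\mathbf e(r\mu))|\ge e^{-CD}.
\end{equation}
\end{lemma}
\begin{proof}
We use the box principle, in the manner of \cite{Wa}. Let $\rho(D)$ be the dimension over $\QQ$ of the span of the monomials in $\mathbf e(\mu)$ with all degrees less than $D$. Covering a large box by translates of a small one gives $\rho((K+3)D)\le(K+3)^3\rho(D)$.

Choose $\rho=\rho(D)$ such monomials that are linearly independent at $\mathbf e(\mu)$. Let each $P_i$ run over their combinations with integer coefficients in $[0,e^D]$. There are at least $e^{(h+1)D\rho}$ choices. By (\ref{growth}), the vectors $(\Theta(\{r\mu\}))_{r\in S_1}$ have supremum norm at most $e^{2D}$.

Some $m$ of the $X_j$ are local coordinates on $\cB_\CC$. In these coordinates $f$ is holomorphic and bounded by $N^C$ on a polydisc of radius $\hf$, and $U$ lies in the concentric polydisc of radius $\frac1{10}$. Replace each $f_1^if_2^{h-i}$ by its Taylor polynomial of degree $(K+2)D$. This shows that our vectors lie within $e^{-KD}$ of one complex subspace of dimension at most $(K+3)^3\rho$.

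In that subspace, a ball of radius $2e^{2D}$ is covered by at most $e^{2(K+3)^4D\rho}=e^{hD\rho}$ balls of radius $e^{-KD}$. So the difference of two choices satisfies $|\Theta(\{r\mu\})|\le4e^{-KD}$ for all $r\in S_1$, while some $P_i(\mathbf e(\mu))$ is non-zero.

The integer $\beta=\sum_iP_i(\mathbf e(\mu))\,\xi_1^i\xi_2^{h-i}$ has $\|\beta\|\le e^{2D}$. For $r\in S_1$ it has $|\sigma_r\beta|\le e^{-(K-1)D}$. By (\ref{norm}), $\beta=0$, so $\Theta(\{r\mu\})=0$ for all $r\in S_1$. Finally, (\ref{norm}) applied to a non-zero $P_i(\mathbf e(\mu))$ shows that the inequality in (\ref{good}) fails for fewer than $\hf\kappa\,\phi(N)$ values of $r$.
\end{proof}

We call the points $\{r\mu\}$ in (\ref{good}) \emph{good}. They may be spread very unevenly over $U$, so we extrapolate only in the directions where they are dense.

\begin{lemma}\label{lm:extra}
There are a number $T\gg\log^3N$, a good point $\nu$, and a non-zero $k\in\ZZ^4$ parallel to $\cB$ with $|k|\le T^2$, such that
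\[
|\Theta(\nu+tk)|\le\exp(-T^{98})\qquad\text{for }|t|\le h+1 .
\]
\end{lemma}
\begin{proof}
Let $\Lambda_0$ and $\Lambda$ consist of the vectors parallel to $\cB$ in $\ZZ^4$ and in $\ZZ^4+\ZZ\mu$. There are $\gg N/\log N$ distinct good points. They lie in one coset of $\Lambda$ and are distinct modulo $\Lambda_0$. Hence $N/\log N\ll[\Lambda:\Lambda_0]\le N$.

Let $\lambda_1\le\dots\le\lambda_m\ll1$ be the successive minima of $\Lambda$, attained at $v_1,\dots,v_m$, and put $\lambda_{m+1}=1$. Since $\lambda_1\ll N^{-1/4}$, there is an index $j\le m$ with
\[
\lambda_j\le T^{-100},\qquad\text{where }T=\lambda_{j+1}^{-1}\log^3N .
\]
Let $\Pi$ be the span of $v_1,\dots,v_j$. Distinct projections of points of $\Lambda$ to $\Pi^\perp$ are at distance at least $\lambda_{j+1}-j\lambda_j\ge\hf\lambda_{j+1}$. A ball of large radius $R$ contains $\gg R^m$ points of $\Lambda_0$, and these have $\ll(R/\lambda_{j+1})^{m-j}$ projections. So two projections coincide for some $R\ll\lambda_{j+1}^{-2}$. This gives a non-zero $k\in\Lambda_0\cap\Pi$ with $|k|\le T^2$.

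For $i\le j$ let $w_i$ be an integer multiple of $v_i$ with length between $T^{-100}$ and $2T^{-100}$. Minkowski's second theorem gives $|v_1\wedge\dots\wedge v_j|\gg\lambda_1\cdots\lambda_j$. So the coordinates of $k$ in the basis $w_i$ are $O(T^{102})$.

Average over the translates of the grid $\{\sum x_iw_i:\ x_i\in\ZZ,\ 0\le x_i<T^{99}\}$. In one translate, a proportion $\gg1/\log N$ of the points are good modulo $\Lambda_0$. The grid has diameter $O(1/T)$, so after a translation by $\Lambda_0$ all these points are good. Let $\nu$ be one of them, and put
\[
\tilde\Theta(x)=\Theta\Big(\nu+\sum x_iw_i\Big).
\]
By (\ref{growth}), $|\tilde\Theta|\le B=\exp(T^{22})$ on the polydisc $|x_i|\le T^{120}$.

Put $q=\lfloor T^{98}\rfloor$. By the density of the zeros we can choose $q$ values of $x_1$, then for each of them $q$ values of $x_2$, and so on, with $\tilde\Theta=0$ at all the resulting points. All these values are integers bounded by $T^{99}$.

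Suppose that an entire function of one variable is bounded by $B$ on $|x|\le T^{120}$, and by $\eta$ at $q$ such integers. By Hermite's interpolation formula, on $|x|\le T^{103}$ it is bounded by
\[
BT^{-16q}+\eta\,\frac{(4T^{103})^{q-1}}{(q-1)!}\ \le\ BT^{-16q}+\eta\,T^{6q}.
\]
Apply this to $x_j,\dots,x_1$ in turn, starting with $\eta=0$. As $j\le3$, we get $|\tilde\Theta|\le3BT^{-4q}\le\exp(-T^{98})$ for $|x_i|\le T^{103}$. This polydisc contains the coordinates of $tk$ for $|t|\le h+1$.
\end{proof}

\subsection{Contiguous relations}

Let $0\le t\le\exp(-T^2)$, and put $u_i=f(\nu+(t+i)k,z)$ for $i=0,\dots,h$. Then $|u_i|\le\exp(T^3)$. Since $k$ is integral, the numbers $\Theta(\nu+(t+i)k)$ are the values at the $u_i$ of a single binary form $\mathcal P$ of degree $h$. By (\ref{good}) and the smallness of $t$, some coefficient of $\mathcal P$ is at least $\hf e^{-CD}$ in absolute value. Lagrange's formula
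\[
\mathcal P(u)=\sum_i\mathcal P(u_i)\prod_{l\ne i}\frac{\det(u,u_l)}{\det(u_i,u_l)}
\]
and Lemma \ref{lm:extra} show that $|\det(u_i,u_l)|\le\exp(-T^{97})$ for some $i\ne l$. Therefore
\begin{equation}\label{small}
R(t,z)=\prod_{i<l}\frac{\det(u_i,u_l)}{\det W(\nu+tk,z)}\qquad\text{satisfies}\qquad|R(t,z)|\le\exp(-T^{96}).
\end{equation}

The elementary shifts raise one exponent by $1$ and lower another by $1$. By the contiguous relations, each of them multiplies $W$ on the left by a fixed matrix over $\QQ(\nu,z)$. Its poles lie on $z=0,1$ and on hyperplanes $\nu_j\in\ZZ$, since elsewhere $\omega_\nu,\partial_z\omega_\nu$ is a basis of cohomology. So $R$ is a rational function of $t$ and $z$.

Suppose that $R(t,z_0)$ vanishes identically in $t$ for some $z_0\ne0,1$. Then two of the $u_i$ are proportional over $\CC(t)$ at $z_0$, so the family $(\nu+tk,z_0)$ is summable. It is not dihedral, as $\nu\in\Delta$. By Theorem \ref{th:list},
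\begin{equation}\label{z0}
(\nu,z_0)\text{ is listed, and $z_0$ lies in a fixed finite set.}
\end{equation}
In particular, $R$ is not the zero function.

Multiplying $O(T^2)$ elementary matrices and clearing denominators, we get
\[
R=z^{e}\,Q/Q_0,\qquad Q,Q_0\in\ZZ[t,z],
\]
where neither polynomial is divisible by $z$. The degrees and $|e|$ are at most $T^3$, and the coefficients are bounded by $\exp(T^3)$.

In the ordinary case $|z|\ge N^{-C}$. In the logarithmic case we claim that $e=0$. At least one of $a,b$ varies with $t$, and each one that varies contributes $(l-i)/t+O(t^{-2})$ to the increment of $\psi(a)+\psi(b)$ between $t+i$ and $t+l$. So this increment is a non-zero rational function. By (\ref{logexp}) and (\ref{wronsk}), $R$ has a finite non-zero limit as $z\to0$ for generic $t$, which proves the claim.

In both cases (\ref{small}) gives $|Q(t,z)|\le\exp(-T^{95})$ for $0\le t\le\exp(-T^2)$. Write $Q=\sum_i q_i(z)\,t^i$. Interpolation in $t$ gives $|q_i(z)|\le\exp(-T^{94})$ for all $i$. A non-zero $q_i$ has integer coefficients and degree at most $T^3$, so it has a root $z_0$ with
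\begin{equation}\label{close}
|z-z_0|\le\exp(-T^{91}).
\end{equation}
All $|q_i(z_0)|$ are then at most $\exp(-T^{90})$. By Liouville's inequality a non-zero one would be at least $\exp(-T^7)$. So $Q(t,z_0)$ vanishes identically. We have $z_0\ne0$ because $z\nmid Q$, and $z_0\ne1$ because $z\in\Omega$. Thus (\ref{z0}) holds, and $(\mu,z_0)$ is listed as well.

It remains to show that $z=z_0$. Since $z_0$ lies in a fixed finite set, (\ref{close}) implies $z_0\in\Omega$; we take $\arg z_0$ close to $\arg z$. By Lemma \ref{lm:M}, $J_N(\mu,z_0)$ splits. Lemma \ref{lm:height} gives a vector $\xi_0\in\OO_E^2$ with $\|\xi_0\|\le N^C$ such that $\sigma_r\xi_0$ is proportional to $f(\{r\mu\},z_0)$ for at least half of the $r\in S_1$.

For these $r$ we have $|\sigma_r\det(\xi,\xi_0)|\le N^C|z-z_0|$. By (\ref{norm}) and (\ref{close}) the determinant is zero. So for some $\nu'\in U$, the vectors $f(\nu',z)$ and $f(\nu',z_0)$ define the same point of $\PP^1$. By (\ref{wronsk}) and compactness of $U$, the map $f_2/f_1$ is injective on a neighbourhood of $z_0$ that does not depend on $\nu'$. Hence $z=z_0$ and $(\mu,z)$ is listed, contrary to our assumption. This proves Theorem \ref{th:split}. \qed

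\begin{thebibliography}{99}\small
\bibitem{AZ} M.~Apagodu, D.~Zeilberger, Searching for strange hypergeometric identities by sheer brute force, arXiv:0802.3832.
\bibitem{BF} F.~Beukers, J.~Forsg{\aa}rd, $\Gamma$-evaluations of hypergeometric series, arXiv:2004.08117.
\bibitem{BH} F.~Beukers, G.~Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} 95 (1989).
\bibitem{BW} F.~Beukers, J.~Wolfart, Algebraic values of hypergeometric functions, in \emph{New Advances in Transcendence Theory}, Cambridge, 1988.
\bibitem{BP} E.~Bombieri, J.~Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989).
\bibitem{Co} A.~M.~Cohen, Finite complex reflection groups, \emph{Ann. Sci. \'Ecole Norm. Sup.} 9 (1976).
\bibitem{CW} P.~B.~Cohen, G.~W\"ustholz, Application of the Andr\'e--Oort conjecture to some questions in transcendence, in \emph{A Panorama of Number Theory}, Cambridge, 2002.
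\bibitem{DM} P.~Deligne, G.~D.~Mostow, Monodromy of hypergeometric functions and non-lattice integral monodromy, \emph{Publ. Math. IH\'ES} 63 (1986).
\bibitem{DiM} J.~D.~Dixon, B.~Mortimer, \emph{Permutation Groups}, Springer, 1996.
\bibitem{vdDM} L.~van den Dries, C.~Miller, On the real exponential field with restricted analytic functions, \emph{Israel J. Math.} 85 (1994).
\bibitem{Eb} A.~Ebisu, Special values of the hypergeometric series, \emph{Mem. Amer. Math. Soc.} 248 (2017); arXiv:1308.5588.
\bibitem{EY} B.~Edixhoven, A.~Yafaev, Subvarieties of Shimura varieties, \emph{Ann. of Math.} 157 (2003).
\bibitem{GS} I.~Gessel, D.~Stanton, Strange evaluations of hypergeometric series, \emph{SIAM J. Math. Anal.} 13 (1982).
\bibitem{HW} A.~Huber, G.~W\"ustholz, \emph{Transcendence and Linear Relations of 1-Periods}, Cambridge, 2022.
\bibitem{IwK} H.~Iwaniec, E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
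\bibitem{Iw} K.~Iwasaki, On some hypergeometric summations, arXiv:1408.5658.
\bibitem{IK} K.~Iwasaki, M.~Kusakabe, Arithmetic constraints on hypergeometric identities, arXiv:2603.14981.
\bibitem{KR} N.~Koblitz, D.~Rohrlich, Simple factors in the Jacobian of a Fermat curve, \emph{Canad. J. Math.} 30 (1978).
\bibitem{LS} F.~Loeser, C.~Sabbah, \'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes, \emph{Comment. Math. Helv.} 66 (1991).
\bibitem{Mi} J.~S.~Milne, Introduction to Shimura varieties, \emph{Clay Math. Proc.} 4 (2005).
\bibitem{PZ} J.~Pila, U.~Zannier, Rational points in periodic analytic sets and the Manin--Mumford conjecture, \emph{Rend. Lincei Mat. Appl.} 19 (2008).
\bibitem{Vi} R.~Vidunas, Dihedral Gauss hypergeometric functions, \emph{Kyushu J. Math.} 65 (2011).
\bibitem{Vi2} R.~Vidunas, Algebraic transformations of Gauss hypergeometric functions, \emph{Funkcial. Ekvac.} 52 (2009); arXiv:math/0408269.
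\bibitem{Wa} M.~Waldschmidt, Transcendance et exponentielles en plusieurs variables, \emph{Invent. Math.} 63 (1981).
\bibitem{Wo} J.~Wolfart, Werte hypergeometrischer Funktionen, \emph{Invent. Math.} 92 (1988).
\end{thebibliography}

\end{document}
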